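# Weak spatial mixing suffices in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anand and Jerrum showed that a soft spin system on ℤ² with weak spatial mixing has a linear-time perfect sampler. Their proof passes through strong spatial mixing, which does not follow from weak mixing in dimension three or more. We prove the result in every dimension, without monotonicity. The reason is structural: every such system is exactly a local image of a system with arbitrarily weak interactions. We deduce a finitary coding with exponential tails and analyticity of the pressure. We also show that weak spatial mixing is *equivalent* to a finite-size condition, to a uniform log-Sobolev inequality on tori, and to O(log n) mixing of Glauber dynamics on tori. The proof is a surgery on graphs that lie over the lattice in several sheets.

## 1. Introduction

### 1.1 Setting

Sites of ℤ^d are *adjacent* if their ℓ^∞ distance is 1. Let 𝒟 = {−1,0,1}^d∖{0}. A *spin system* consists of a finite set S, a field b: S→(0,∞), and matrices A_e: S×S→[0,∞) for e∈𝒟, with A_{−e} the transpose of A_e. A configuration σ receives a factor b(σ_x) for each site and a factor A_{y−x}(σ_x,σ_y) for each edge xy. Nearest-neighbour models are the case where A_e≡1 for diagonal e. A configuration is *admissible* if all its factors are positive.

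The system is *permissive* if for all spins (a_e)_{e∈𝒟} there is a spin a with A_e(a,a_e)>0 for every e. An admissible configuration on any set of sites then extends greedily to all sites. The system is *soft*, as in [AJ2], if one spin a works for all (a_e). Strictly positive interactions and the hard-core model are soft.

Write μ_V^τ for the Gibbs distribution on a finite set V with boundary condition τ, and μ_n for the Gibbs distribution on the torus 𝕋_n=(ℤ/nℤ)^d. *Weak spatial mixing* (WSM) with a nonincreasing rate f means that

$$\|\mu_V^\tau-\mu_V^{\tau'}\|_U\le |U|\,f(\operatorname{dist}(U,V^c))$$

for all finite U⊂V⊂ℤ^d and all admissible τ,τ′. The left side is the total variation distance between the marginals on U. *Exponential WSM* means that f decays exponentially. It implies that the infinite-volume Gibbs measure μ is unique. This is the definition in [Sp], and the condition used in [AJ2] implies it.

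*Strong* spatial mixing asks for decay in the distance from U to the sites where τ and τ′ differ. It can fail while WSM holds, because influence can travel along a boundary.

### 1.2 Previous results

* **Under strong spatial mixing**, one has log-Sobolev inequalities and optimal mixing [SZ, MO, DSVW], finitary codings with exponential tails [Sp], and linear-time perfect samplers [FGY, AJ1].
* **In two dimensions**, weak mixing implies strong mixing for squares (Martinelli, Olivieri and Schonmann [MOS]; see also [O2]). This underlies the sampler of Anand and Jerrum [AJ2]. The implication fails in higher dimensions [Sh].
* **For monotone systems**, such as the Ising and random-cluster models, weak mixing gives exponential ergodicity [MO], codings with exponential tails [BS, HS], and optimal mixing on tori [GS]. Ott [O1] deduced analyticity of the pressure for the Ising model. He remarked that his key estimate should hold for most weakly mixing models.
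* **For general systems with exponential WSM in d≥3**, the best perfect simulation result I know is Spinka's finitary coding with power-law tails [Sp]. It does not give finite expected running time, even for one site.

Recently Yin and Khemani [YK] obtained spectral gaps from a decay-of-correlations hypothesis that does not require strong spatial mixing. Their results cover the Potts model throughout its high-temperature phase. See also [BGPZ] on Potts Glauber dynamics. I make no claim of priority for spectral gaps.

### 1.3 New results

**Theorem 1 (perfect sampling).** *Let d≥1, and let a permissive spin system on ℤ^d have exponential WSM.*

*(a) There is an algorithm that, given a finite set U, outputs an exact sample of the marginal of μ on U in expected time O(|U|).*

*(b) μ is a translation-equivariant finitary factor of an i.i.d. field, and the coding radius has exponential tails.*

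In (a), unit cost is charged for an operation on coordinates, a dictionary access, or a draw from a fixed finite distribution. In (b), the coding radius is the distance to which the i.i.d. field must be read to determine the spin at the origin.

The next two theorems use a finite-size quantity. For finite K⊂ℤ^d, consider the shell {x : 1≤dist(x,K)≤w}. Put a boundary spin on each edge leaving the shell, writing ξ for those on edges into K and ζ for the others. Let Z(ξ,ζ) be the partition function of the shell, and set

$$\delta(K,w)=\max\log\frac{Z(\xi,\zeta)Z(\xi',\zeta')}{Z(\xi,\zeta')Z(\xi',\zeta)},\qquad \varepsilon(w)=\max_{\operatorname{diam}K\le 3^{d+2}w}\delta(K,w).$$

Exponential WSM implies that ε(w) decays exponentially (Lemma 5).

**Theorem 2 (exact high-temperature representation).** *There are constants C₁,C₂, depending only on d, with the following property. Take any permissive system, any w≥1, and n≥L:=C₁w. Cut 𝕋_n into a grid of boxes B, called blocks, with side lengths in [L,2L]. Then there are independent finite-valued random variables ω_B and functions*

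$$\Phi_B(\omega)\in S^B,\qquad g_B(\omega)\in[e^{-\eta},1],\qquad\text{where }\eta=C_2\,\varepsilon(w),$$

*each depending only on the variables of B and the blocks touching B, such that*

$$\mu_n(\sigma)=\frac{\mathbb E\big[\mathbf 1\{\Phi(\omega)=\sigma\}\prod_B g_B(\omega)\big]}{\mathbb E\big[\prod_B g_B(\omega)\big]}.$$

In Glauber dynamics each site is resampled from its conditional law at rate 1. Let t_mix(n) be the mixing time on 𝕋_n from the worst admissible start. Let Var_x denote variance given all spins except the one at x.

**Theorem 3 (characterization).** *There is ε_d>0, depending only on d, such that the following are equivalent for every permissive system.*

1. *Exponential WSM holds.*
2. *WSM holds with a rate satisfying liminf r^{d−1}f(r)=0.*
3. *ε(w)<ε_d for some w.*

*For soft systems they are also equivalent to each of the following.*

4. *There is c<∞ such that Ent_{μ_n}(F) ≤ c Σ_x μ_n[Var_x √F] for all n≥3 and all F≥0.*
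5. *t_mix(n)=O(log n).*
6. *liminf t_mix(n)/n=0.*

So for every soft system the mixing time on tori is either O(log n) or Ω(n), and WSM decides which.

**Corollary 4.** *Among permissive systems, exponential WSM is an open condition on (b,A). It implies that the pressure is analytic at 0 in the strength of any translation-invariant local perturbation. For soft systems it also implies the log-Sobolev inequality for μ, and exponential convergence of infinite-volume Glauber dynamics, uniformly over admissible starts.*

For example, the ferromagnetic Potts model has exponential WSM for all d, all q and all β<β_c, by [DRT] (see [Sp]). Statements 4 and 5 therefore hold in that whole range.

Section 8 extends the results to positive finite-range interactions, and shows that Theorem 1(b) is false without permissiveness. The constants in this paper are very large. Nothing is claimed about sampling in boxes with arbitrary boundary conditions.

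### 1.4 The idea

WSM says that almost no influence crosses a thick *closed* shell. It says nothing about a wall with an edge, since influence can run around the edge. We close such walls by continuing them on an auxiliary copy of the lattice, which is later discarded.

Working on spaces immersed in the lattice is the idea of Kirby's torus trick, used for quantum lattice systems in [Ha, SHM]. I was also guided by Kitaev's heuristic of assembling an invertible quantum state from small pieces by surgery. No results from those works are used.

Throughout, C denotes a constant depending only on d. The system is permissive, and o∈S is a fixed spin.

## 2. Unfoldings

An *unfolding* is a finite simple graph G with a map π to 𝕋_n that sends edges to edges and sends distinct neighbours of any vertex to distinct sites. We identify unfoldings that are isomorphic over 𝕋_n. We say G has *at most m sheets* if every site has at most m preimages. Induced subgraphs and disjoint unions of unfoldings are unfoldings. Vertex sets are identified with the subgraphs they induce. Distances are graph distances in G, and N_r(K)={v : dist(v,K)≤r}.

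A *chart of radius r at v* is a graph homomorphism φ from [−r,r]^d∩ℤ^d to G with φ(0)=v and π(φ(z))=π(v)+z. The *depth* dep_G(v)∈{0,1,…,∞} is the supremum of the radii of charts at v. We use three immediate facts.

* The image of a chart of radius r at v is N_r(v).
* Depth changes by at most 1 along an edge.
* If dep_G(v)≥r and N_r(v)⊂U, then v has depth at least r in U, and in any unfolding containing U.

A *stub* is a pair (v,e), with e∈𝒟, such that v has no neighbour over π(v)+e. Vertices of positive depth have no stubs. A *state* (σ,τ) assigns spins σ to the vertices and τ to the stubs. Its weight is

$$\mathrm{wt}_G(\sigma,\tau)=\prod_v b(\sigma_v)\prod_{\text{edges }uv}A_{\pi(v)-\pi(u)}(\sigma_u,\sigma_v)\prod_{\text{stubs }(v,e)}A_e(\sigma_v,\tau_{v,e}).$$

The partition function Σ_σ wt_G(σ,τ) is positive for every τ. Indeed, start from any σ and visit the vertices in turn, giving each a spin that makes all factors at that vertex positive.

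For a positive matrix M, let

$$\Delta(M)=\max\log\frac{M(i,j)M(i',j')}{M(i,j')M(i',j)}.$$

We need two properties.

**(Δ1)** If P and Q are nonnegative and PMQ is positive, then Δ(PMQ)≤Δ(M). To see this, sum the defining inequalities with nonnegative coefficients. In particular, the ratio of two nonzero nonnegative combinations of rows of M varies over the columns by a factor of at most e^{Δ(M)}.

**(Δ2)** Δ(M⊗M′)=Δ(M)+Δ(M′).

Let Sh_R(K)=N_R(K)∖K, and suppose its vertices have no stubs in G. As an unfolding in its own right, this shell has *inner* stubs, which lead to K, and *outer* stubs, which lead to vertices at distance R+1 from K. Its partition function is a matrix Z(ξ,ζ) indexed by the inner and outer values. Put δ_G(K,R)=Δ(Z). This extends the definition in §1.3. By (Δ2), δ_G(·,R) is additive over sets at mutual distance at least 2R+2.

Fix w≥1 and define

$$W=3^dw,\qquad r_k=11\cdot14^k\,W\quad(0\le k\le d),\qquad \Lambda=4r_d .$$

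Assume n≥10Λ. A vertex set is *k-narrow* if, for each i>k, the i-th coordinates of its projection lie in an arc of ℤ/nℤ of length at most Λ. Every set is d-narrow, and a 0-narrow set is bounded in all directions.

*Marks at scale R* are points of ℤ/nℤ whose consecutive gaps all lie in [12R,24R].

## 3. Little influence crosses a shell in any unfolding

We first pass from total variation to ratios, in the spirit of Alexander [Al].

**Lemma 5.** *Let w≥9, let K⊂ℤ^d have diameter at most 3^{d+2}w, and let V={2≤dist(·,K)≤w−1}. There is U⊂V, with |U|≤Cw^{d−1} and dist(U,V^c)≥w/3−1, for which the following holds. If ‖μ_V^τ−μ_V^{τ′}‖_U≤a<1 for all admissible τ,τ′, then δ(K,w)≤−2log(1−a).*

*Proof.* Let U be the smallest of the layers {dist(·,K)=j} with w/3≤j≤2w/3. Let p_{ξζ} be the marginal on U of the Gibbs distribution of the shell with boundary values ξ,ζ. Conditioning on layers 1 and w shows that p_{ξζ} is a mixture of marginals of measures μ_V^τ with τ admissible. So any two such laws p,p′ are within total variation a, and Σ_y √(p(y)p′(y)) lies in [1−a,1].

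Since U separates the inner stubs from the outer ones, p_{ξζ}(y) has the form F_ξ(y)F′_ζ(y)/Z(ξ,ζ). Hence

$$\sqrt{p_{\xi\zeta'}(y)\,p_{\xi'\zeta}(y)}=\sqrt{p_{\xi\zeta}(y)\,p_{\xi'\zeta'}(y)}\;\sqrt{\frac{Z(\xi,\zeta)Z(\xi',\zeta')}{Z(\xi,\zeta')Z(\xi',\zeta)}}.$$

Summing over y gives the bound. ∎

A shell in an unfolding need not embed in the lattice, so WSM does not apply to it directly. The next lemma lets us cut it into shells that do embed.

**Lemma 6 (splitting).** *Let K be a vertex set of an unfolding G, let s=dist(·,K), and let R≥1. Suppose no vertex with s≤3R has a stub. Let u be an integer-valued function that changes by at most 1 along edges. Put*

$$K_1=\{s\le R,\ u\le R\},\qquad K_2=\{R<s\le2R,\ u\ge0\}.$$

*Then δ_G(K,3R) ≤ δ_G(K₁,R)+2δ_G(K₂,R).*

*Proof.* Let Ω=Sh_{3R}(K), with matrix Z(ξ,ζ). The set Ω∖K₂ is the disjoint union of

$$I=\{1\le s\le R\},\qquad P=\{R<s\le 2R,\ u<0\},\qquad O=\{2R<s\le3R\}.$$

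No edge joins I to O. The stubs of Ω∖K₂ are those of Ω together with those leading to K₂. Write γ for the values on the latter, and Y(γ;ξ,ζ) for the partition function of Ω∖K₂.

*Any weighting of γ gives almost the same matrix.* The shell Sh_R(K₂) lies in Ω∖K₂, and its inner stubs are exactly those carrying γ. View Y as a matrix with rows γ and columns (ξ,ζ). It is the matrix of that shell times a nonnegative matrix, so Δ(Y)≤δ_G(K₂,R).

Summing over the spins on K₂ expresses Z as a nonnegative combination of the rows of Y. Let Z_h=Σ_γ h(γ)Y(γ;·,·) be any other nonzero nonnegative combination. By (Δ1), the ratio Z/Z_h varies by a factor of at most e^{Δ(Y)}. Therefore

$$\Delta(Z)\le\Delta(Z_h)+2\delta_G(K_2,R).\tag{1}$$

*One weighting closes the wall P.* Suppose u(v)≤0. If s(v)≤2R, then dist(v,K₁)=max(s(v)−R,0), as one sees by following a shortest path towards K. If s(v)>2R, then dist(v,K₁)>R.

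All neighbours of P have u≤0. It follows that Sh_R(K₁) is the disjoint union of P and a set J⊂{u≥0}, and that:

* edges from P to I are inner stubs of Sh_R(K₁);
* edges from P to O are outer stubs of Sh_R(K₁);
* edges from P to K₂ are exactly the edges from P to J.

Write α, β and γ_P for the values on these three kinds of stubs of P. Give the value o to every stub of Sh_R(K₁) at a vertex of J, and sum over the spins on J. This exhibits a submatrix of the matrix of Sh_R(K₁) of the form

$$M(\alpha,\beta)=\sum_{\gamma_P}h_J(\gamma_P)\,Z_P(\alpha,\beta,\gamma_P),$$

where h_J≥0 is nonzero and Z_P is the partition function of P. Thus Δ(M)≤δ_G(K₁,R).

Let h(γ)=h_J(γ_P) if all other entries of γ equal o, and h(γ)=0 otherwise. Summing over the spins on I and on O gives

$$Z_h(\xi,\zeta)=\sum_{\alpha,\beta}F_I(\xi,\alpha)\,M(\alpha,\beta)\,F_O(\beta,\zeta)$$

with F_I,F_O≥0. So Δ(Z_h)≤Δ(M), and (1) completes the proof. ∎

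**Lemma 7.** *Let G have at most m sheets. If K is 0-narrow and its vertices have depth at least 10W+1, then δ_G(K,W)≤Cm ε(w).*

*Proof.* Start with the family {K}. For k=d,d−1,…,1, put R=3^{k−1}w and choose marks at scale R. Let u(v) be the distance from the k-th coordinate of π(v) to the marks, minus R+1. Apply Lemma 6 to each set of the family.

In the k-th coordinate, K₁ lies within 2R+1 of the marks, and K₂ lies at distance at least R+1 from them. So each splits into at most C pieces that are at mutual distance at least 2R+2 and have extent at most 24R in that coordinate. These pieces form the new family.

Each step enlarges a set by distance at most 2R. All sets therefore stay within distance W−w of K, which justifies the use of Lemma 6. The steps after step k enlarge a set by at most 3^{k−1}w in total. We obtain

$$\delta_G(K,W)\le 2^d\sum_{K'}\delta_G(K',w),$$

with at most C terms. Each π(K′) lies in a box of diameter at most 26W/3<9W, and the vertices of K′ have depth at least 9W+w+1.

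Enlarge this box by w+1 on every side. The chart at any vertex of K′ lifts the enlarged box to G. Two lifts that share a vertex coincide, because π is injective on neighbourhoods. So Sh_w(K′) is a union of at most m disjoint, mutually nonadjacent shells, each isomorphic to a shell in the definition of ε(w). By (Δ2), δ_G(K′,w)≤mε(w). ∎

## 4. Building the lattice in boundedly many moves

This section is purely combinatorial. Call a pair (G,K) *k-good* if

* **(a)** every vertex outside K with a neighbour in K has depth at least r_k in G, and
* **(b)** every connected component of N_{r_k}(K) is k-narrow.

There are two kinds of *move*. A *deletion* passes from G to G−K, for any K. An *insertion* passes from G−K to G, provided (G,K) is 0-good. So an insertion fills bounded, well-separated holes, each surrounded by a thick shell with no stubs. A move remains a move after taking the disjoint union with a fixed unfolding.

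**Proposition 8.** *Let 0≤k≤d, let (G,K) be k-good, and let G have at most m sheets. Then at most C moves lead from G−K to*

$$G-\{v\in K:\operatorname{dep}_G(v)<r_k\}.$$

*All intermediate unfoldings have at most Cm sheets. Every deleted or inserted vertex lies over π(N_{r_k}(K)).*

*Proof.* We use induction on k. For k=0, use one insertion and one deletion.

Let k≥1 and ρ=r_{k−1}, so that r_k=14ρ. Choose marks at scale ρ. On any unfolding, let t(v) be the k-th coordinate of π(v), and let u(v) be the distance from t(v) to the marks.

**Step A.** *If every component of an unfolding H is k-narrow, then boundedly many moves lead from the empty graph to {dep_H≥6ρ}.*

On H define

$$\psi=\max(u-3\rho,\ 2\rho-\operatorname{dep}_H),$$

which changes by at most 1 along edges. Put

$$M=\{\operatorname{dep}_H>4\rho\},\qquad Y=\{|\psi|\le2\rho\},\qquad Q=\{|\psi|\le\rho\}.$$

It helps to picture H as a horizontal strip in the plane. Then M is a narrower strip, and Y is a row of rings, one at each mark. Each ring crosses M twice. We will attach it to M at the left crossing and let it pass over M at the right crossing.

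We have Y⊂{u≤5ρ}, so each v∈Y has a unique nearest mark c(v), and c is constant on components of Y. Also M∩Y=M∩{ρ≤u≤5ρ}. Let F be the part of M∩Y where t=c−u. No edge joins F to the rest of M∩Y.

Form Ĥ from disjoint copies of the graphs M and Y by identifying their copies of F. If v∈F, then any neighbour of v in H that lies in both M and Y lies in F. So the natural map Ĥ→H is injective on neighbourhoods, and Ĥ is an unfolding. It contains M and Y as induced subgraphs, and it has at most twice as many sheets as H. We regard Q as a subset of the copy of Y.

A vertex of Q has depth at least ρ in H, and its ρ-neighbourhood lies in Y. So it has depth at least ρ in both Y and Ĥ.

The components of Y are (k−1)-narrow, so the pair (Y,Y) is (k−1)-good. By induction and a deletion, we can pass from the empty graph to Q.

We claim that (Ĥ,Ĥ∖Q) is also (k−1)-good. Condition (a) was just checked. For (b), define θ: Ĥ→ℤ/nℤ by

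$$\theta=t\ \text{ on }M,\qquad \theta=c-3\rho-\psi\ \text{ on }Y.$$

On F we have ψ=u−3ρ and t=c−u, so the two definitions agree. The function θ changes by at most 1 along edges, and it differs from t by at most 10ρ.

Suppose θ(v)+3ρ is a mark. Then v belongs to the copy of Y and ψ(v)=0. (If v∈M, then u(v)=3ρ and v∈F.) The chart of radius ρ at v lies in Q, so v∉N_ρ(Ĥ∖Q).

Hence on each component of N_ρ(Ĥ∖Q), the function θ stays in an arc of length at most 24ρ, and t stays in an arc of length at most 44ρ≤Λ. The component maps to a connected subset of H, which controls the coordinates beyond k. This proves the claim.

By induction we can pass from Q to an induced subgraph of Ĥ containing every vertex of depth at least ρ in Ĥ. A vertex of M with dep_H≥6ρ has its ρ-neighbourhood in M, so it is included. A deletion finishes Step A.

**Step B.** *We build a separate copy of the filling and sew it in.*

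Let s=dist_G(·,K), and put

$$\Sigma=\{1\le s\le8\rho\},\qquad P=\{s\le8\rho,\ \operatorname{dep}_G\ge6\rho\}.$$

By (a), Σ⊂P. By (b), Step A applies to H=N_{14ρ}(K), and every vertex of P has depth at least 6ρ in H. So we can pass from G−K to the disjoint union

$$H_0=(G-K)\sqcup P.$$

Each v∈Σ now has two copies: v′ in G−K and v″ in P. Call an edge xy of G a *seam edge* if s(x)=4ρ and s(y)=4ρ+1. To *switch* it is to replace x′y′ and x″y″ by x′y″ and x″y′. Switching any set of seam edges gives an unfolding on the same vertex set, with the same map to G. We pull s back along this map.

Let H₁ be obtained by switching the seam edges with u(x)≤2ρ. Let H₂ be obtained by switching all seam edges. Then

$$H_2\cong\big(G-\{v\in K:\operatorname{dep}_G(v)<6\rho\}\big)\sqcup\Sigma .$$

So it suffices to reach H₂ and then delete. We use the following observation.

(∗) *Let v∈H_i satisfy |s(v)−4ρ|≤2ρ. Suppose the seam edges inside the ρ-neighbourhood of its image in G are all switched or all unswitched. Then v has depth at least ρ in H_i.*

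Indeed, that neighbourhood lies in Σ and is the image of a chart. In either case its preimage consists of two disjoint copies of it.

In the common vertex set of the H_i, define

$$K_1=\{|s-4\rho|\le\rho,\ u\le3\rho\},\qquad K_2=\{|s-4\rho|\le\rho,\ u>\rho\}.$$

Then H₀−K₁=H₁−K₁ and H₁−K₂=H₂−K₂.

Both (H₁,K₁) and (H₂,K₂) are (k−1)-good:

* For (a), consider a vertex outside K₁ and adjacent to it. Its image in G is at distance more than ρ from {s=4ρ, u≤2ρ}, so (∗) applies with no edge switched. In H₂, (∗) applies to every vertex in or adjacent to K₂.
* For (b), we have N_ρ(K₁)⊂{u≤4ρ} and N_ρ(K₂)⊂{u>0}. This bounds the extent of their components in coordinate k by 24ρ. These components map to connected subsets of N_{r_k}(K), which controls the later coordinates.

Starting from H₀, delete K₁ and apply the induction hypothesis to (H₁,K₁). This restores all vertices of K₁ that have depth at least ρ in H₁. By (∗), these include all vertices of K₁ with u≤ρ. So the vertices still missing lie in K₂.

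Delete the rest of K₂ and apply the induction hypothesis to (H₂,K₂). By (∗), all of K₂ is restored. We have reached H₂.

In all we used the induction hypothesis four times, on unfoldings with at most 2m sheets, together with boundedly many deletions. Every deleted or inserted vertex lay over π(N_{r_k}(K)). Since k≤d, the stated bounds follow. ∎

## 5. From moves to circuits: proof of Theorem 2

Call a nonnegative measure on the states of G *Gibbsian* if it has the form wt_G(σ,τ)h(τ) for some h≥0. We attach to each move a local operation that preserves this property exactly.

**Deletion.** Give each new stub the spin of the deleted vertex to which it led. Then forget the deleted vertices and their stubs. Summing over the forgotten values changes only h, so the measure stays Gibbsian.

**Insertion.** Let (G,K) be 0-good, and let G have at most m sheets. We use one *gate* for each component D of N_{r_0}(K). Put K_D=K∩D and Σ=Sh_W(K_D). Then N_{W+1}(K_D)⊂D, so different gates do not interfere. By (a), the vertices of Σ have no stubs in G.

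A state of G−K gives values ξ to the inner stubs of Σ. Its spins at distance W+1 from K_D give values ζ to the outer stubs. Let Z(ξ,ζ) be the matrix of Σ. Let Z′(ζ) be the partition function of K_D∪Σ, with ζ on the outer stubs and o on the stubs of G at K_D. Define

$$g_D(\xi,\zeta)=c_D(\xi)\,\frac{Z'(\zeta)}{Z(\xi,\zeta)},$$

where c_D(ξ) is chosen so that the maximum over ζ equals 1.

The gate does three things:

1. It multiplies the mass of the current state by g_D(ξ,ζ).
2. It forgets ξ and the spins on Σ.
3. It puts o on the stubs of G at K_D, and draws spins on K_D∪Σ from the Gibbs distribution whose partition function is Z′(ζ).

**Lemma 9.** *Insertion maps Gibbsian measures to Gibbsian measures, and e^{−Cmε(w)}≤g_D≤1. If Σ is empty, then g_D=1.*

*Proof.* Start from wt_{G−K}·h. Summing over the old spins on Σ produces the factor Z(ξ,ζ). Multiplying by g_D turns it into c_D(ξ)Z′(ζ). Drawing the new spins replaces Z′(ζ) by their weight.

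After doing this for every D, the measure is wt_G times a function of the stub values of G. That function is the sum of h·∏_D c_D(ξ_D) over the forgotten values (ξ_D), times the indicator that all stubs at K carry o. So the measure is Gibbsian.

The function Z′ is a nonnegative combination of rows of Z. By (Δ1), g_D≥exp(−δ_G(K_D,W)).

Let K° be the set of vertices of K_D that have a neighbour outside K_D. It is 0-narrow, and its vertices have depth at least r₀−1≥10W+1. The shell Sh_W(K°) is the union of Σ and a subset of K_D∖K°, with no edges between the two. So (Δ2) and Lemma 7 give

$$\delta_G(K_D,W)\le\delta_G(K^\circ,W)\le Cm\,\varepsilon(w).$$

If Σ is empty, there is only one ζ, so g_D=1. ∎

Give each gate an independent finite-valued *seed*, which lists a sample of its output for every possible input. A sequence of moves then becomes a *circuit*. Given the input and the seeds, it produces an output state and a weight Γ=∏g_D, the product being over all gates.

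Locate each gate at some site of π(D), and each spin or stub value at the projection of its vertex. One move carries information a distance of at most Λ. So in a circuit of T moves, each output value and each g_D depends only on seeds and inputs within distance TΛ.

**Proof of Theorem 2.** The pair (𝕋_n,𝕋_n) is d-good, and every vertex of the torus has infinite depth. By Proposition 8, some T≤C moves lead from the empty graph to 𝕋_n, through unfoldings with at most C sheets.

Run the circuit on the unit mass at the empty state. By Lemma 9, the measure σ↦𝔼[Γ·1{output=σ}] is Gibbsian and nonzero. The torus has no stubs, so this measure is a multiple of μ_n.

Choose C₁ so that L≥max(T,10)Λ. Let ω_B collect the seeds of the gates located in B. Let g_B be the product of their weights, and let Φ_B be the output on B. These functions have the required locality.

It remains to bound g_B. If a gate has nonempty Σ, then D contains the image of a chart of radius r₀−1, so |D|≥r₀^d. The sets D within one move are disjoint. So each block contains at most CT(2L+2Λ)^d/r₀^d≤C such gates. Lemma 9 gives g_B≥e^{−C₂ε(w)}. ∎

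## 6. Proof of Theorem 3 and Corollary 4

**1⇒2** is trivial.

**2⇒3.** Apply Lemma 5 with w=3(r+1), along a sequence on which r^{d−1}f(r)→0. This gives liminf ε(w)=0.

For the next two implications, assume statement 3 and apply Theorem 2. Let ν be the law of ω tilted by ∏g_B, so that X=Φ(ω) has law μ_n under ν.

Under ν, the conditional law of ω_B given all other variables depends only on blocks within block distance 2. Its density with respect to the untilted law lies between e^{−3^dη} and e^{3^dη}. We choose ε_d so that η is small enough, in terms of d alone, for the two arguments below.

**3⇒1.** Any two of these conditional laws for ω_B are within total variation 3^dη. Assume 15^dη≤1/2.

Condition ν on two different assignments to a set 𝒜 of blocks. Couple the heat-bath chains of the two conditioned measures by updating the same block with an optimal coupling. A stationary law of the coupled chain is a coupling of the two measures. Its disagreement probabilities satisfy

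$$p_B\le3^d\eta\sum_{B':\,\operatorname{dist}(B,B')\le2}p_{B'}\le\tfrac12\max_{B':\,\operatorname{dist}(B,B')\le2}p_{B'}\qquad(B\notin\mathcal A).$$

Hence p_B≤2^{−dist(B,𝒜)/2}.

Given finite U⊂V⊂ℤ^d, embed N₁(V) in a large torus. An admissible boundary condition on the neighbours of V extends to an admissible configuration of the torus. So μ_V^τ is the law of X on V given some value of X off V.

Let 𝒜 consist of the blocks that meet the complement of V, and the blocks touching those. The conditioning event is determined by the variables in 𝒜. The spins on U are determined by at most 3^d|U| variables, each at block distance at least dist(U,V^c)/(2L)−3 from 𝒜. A union bound gives exponential WSM.

For the remaining implications the system is soft.

**3⇒4.** We use the following special case of a theorem of Caputo, Menz and Tetali [CMT, Theorem 2.1].

> For every k there is a(k)>0 with the following property. Let ν be a strictly positive measure on a finite product of finite sets. Suppose the conditional law of each coordinate depends only on its neighbours in a graph of maximum degree k. Suppose also that changing one neighbour changes each conditional probability by a factor of at most e^{a(k)}. Then Ent_ν(F) ≤ 2 Σ_i ν[Ent(F | all coordinates except i)] for all F≥0.

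This applies to our ν when 2·3^dη≤a(5^d). Let B⁺ be the union of B and the blocks touching it. The spins X off B⁺ are determined by the variables other than ω_B. Conditioning on less information can only increase expected conditional entropy. Therefore

$$\operatorname{Ent}_{\mu_n}(F)=\operatorname{Ent}_\nu(F\circ\Phi)\le2\sum_B\mu_n\big[\operatorname{Ent}(F\mid\text{spins off }B^+)\big].$$

In a soft system, Glauber dynamics on any finite set with an admissible boundary condition is irreducible, since every spin can be changed to the safe one. A finite irreducible reversible chain satisfies a log-Sobolev inequality [DS]. There are finitely many shapes B⁺ and boundary conditions. So each term on the right is at most a fixed constant times Σ_{x∈B⁺} μ_n[Var_x√F].

Each site lies in at most 3^d sets B⁺, which gives statement 4 for large n. Irreducibility handles the finitely many remaining n.

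**4⇒5.** The log-Sobolev inequality makes relative entropy decay exponentially, at a rate independent of n [DS]. The initial relative entropy is O(n^d). By Pinsker's inequality, the total variation distance from μ_n at time t is at most

$$O(n^{d/2}e^{-c't})\tag{2}$$

for some c′>0 independent of n.

**5⇒6** is trivial.

**6⇒3.** We recall the standard bound on propagation speed. Suppose two processes start equal on V and perform Glauber updates in V with the same clocks and random numbers, whatever they do outside V. Let r=dist(U,V^c). They can differ on U at time t only if clocks ring in order along a path of r sites ending in U. This has probability at most

$$|U|\,(3^dt)^r/r!.\tag{3}$$

Take n→∞ along a sequence with t_mix(n)/n→0. Put w=⌊n/3^{d+3}⌋ and t=w/(30·3^d). Let K, U and V be as in Lemma 5. The set N_{w+1}(K) embeds in 𝕋_n.

Start from μ_n conditioned on an admissible boundary condition τ for V. Run the full dynamics, and also the dynamics with all sites outside V frozen. The second process always has law μ_V^τ on V. At time t the first is within o(1) of μ_n, because t/t_mix(n)→∞. By (3), the two agree on U with probability 1−o(1).

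So ‖μ_V^τ−μ_n‖_U=o(1), uniformly in K and τ. Lemma 5 gives ε(w)→0 along the sequence. ∎

**Proof of Corollary 4.** Permissiveness is an open condition, and ε(w) is continuous on permissive systems. So openness follows from statement 3.

For analyticity, let φ be a real local function, and let F be the sum of its translates over 𝕋_n. Let F_B be the sum over translates by sites of B. Fix a small η₀=η₀(d)>0. Choose w so that η≤η₀ and L exceeds the range of φ. Then

$$\mu_n[e^{zF}]=\frac{\mathbb E\prod_B(1+\chi_B)}{\mathbb E\prod_Bg_B},\qquad\text{where }1+\chi_B=g_B\,e^{zF_B\circ\Phi}.$$

There is z₀>0, independent of n, such that |χ_B|≤2η₀ for all complex |z|<z₀. Each χ_B depends only on variables within block distance 2.

Expand the product. The numerator becomes a polymer partition function. Its polymers are sets P of blocks connected by steps of length at most 4, with activities a(P)=𝔼∏_{B∈P}χ_B. Two polymers are compatible if their distance exceeds 4. The Kotecký–Preiss criterion [KP] says that this partition function is nonzero if

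$$\sum_{P'\text{ incompatible with }P}|a(P')|\,e^{|P'|}\le|P|\qquad\text{for all }P.$$

Since |a(P)|≤(2η₀)^{|P|}, this holds for small η₀.

So the functions n^{−d}log μ_n[e^{zF}] are analytic on |z|<z₀. They vanish at 0 and their real parts are uniformly bounded above, so they form a normal family. For real z they converge to the change in pressure. Vitali's theorem shows that this change is analytic.

Now let the system be soft. By uniqueness μ_n→μ, so statement 4 passes to μ for local functions. Finally, fix a local observable and an admissible start. Compare the infinite-volume dynamics at time t with the dynamics on a torus of side ⌈Ct⌉, started from an admissible configuration that agrees with the given one on a box of half that side. The errors from (3), from (2), and from replacing μ_n by μ using WSM are all exponentially small in t. ∎

## 7. Perfect sampling: proof of Theorem 1

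We construct a box update that preserves μ exactly and, with high probability, moves information only a short distance, *even along the boundary of the box*. We then couple from the past [PW], as in [BS, Sp].

**The update.** Let w be large and N=w^{d+2}. Let K be a cube of side N, and let V=N_{r_d+1}(K). Regard V as an unfolding by embedding it in a large torus.

The pair (V,K) is d-good, and all vertices of K have depth at least r_d. Delete K, and then return to V using Proposition 8. This gives a circuit from states of V to states of V, with three properties.

* *It leaves the stub values of V unchanged.* The outermost layer of V is never deleted, and nothing is inserted over the complement of V.
* *It is local.* For some ℓ with r_d<ℓ≤Cw, the output spin at x depends only on seeds and on input spins within distance ℓ. If dist(x,K^c)>ℓ, it depends only on seeds, because K was deleted first.
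* *Its weight is close to 1.* There are at most CN^d gates, so 1−p≤Γ≤1 for all inputs and seeds, where p=CN^dε(w).

Fix a boundary condition τ. By Lemma 9 and the first property, the weighted circuit maps μ_V^τ to a Gibbsian measure with the same stub values. That measure is c(τ)μ_V^τ, where c(τ) is the mean of Γ.

Define a random update of V as follows. Run the circuit and draw an independent uniform Θ∈[0,1]. If Θ≤Γ, keep the output of the circuit. Otherwise replace the spins on V by a fresh sample from μ_V^τ.

This update maps μ_V^τ to

$$c(\tau)\mu_V^\tau+(1-c(\tau))\mu_V^\tau=\mu_V^\tau .$$

So it preserves μ exactly. Its randomness consists of the seeds, Θ, and one fresh sample for each τ. This can be taken finite-valued, because Θ is only compared with finitely many numbers.

Given the randomness, the new spin at x∈V is a function of the old spins on the set

$$\operatorname{Dep}(x)=\begin{cases}N_1(V)&\text{if }\Theta>1-p,\\ \varnothing&\text{if }\Theta\le1-p\text{ and }\operatorname{dist}(x,K^c)>\ell,\\ N_\ell(x)&\text{otherwise.}\end{cases}$$

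The sites with dist(x,K^c)≤ℓ form a fraction at most Cℓ/N of V. Therefore

$$\kappa:=\frac1{|V|}\sum_{x\in V}\mathbb E|\operatorname{Dep}(x)|\le CN^{2d}\varepsilon(w)+C\,\frac{w^{d+1}}{N}.$$

By Lemma 5, ε(w) decays exponentially. Fix w so that p<1 and κ≤1/2.

**Coupling from the past.** In one *round*, each z∈ℤ^d independently becomes a candidate with probability 1/|V|. A candidate is *active* if there is no other candidate within distance diam(V)+2. For each active z, apply an independent copy of the update to z+V. These boxes are disjoint and nonadjacent, so a round preserves μ.

Let a>0 be the probability that a given site lies in an active box. For a site in no active box, put Dep(x)={x}. By translation invariance, in one round

$$\mathbb E|\operatorname{Dep}(x)|=1-a+a\kappa\le1-a/2 .$$

Take independent rounds at times −1,−2,…. Let U₀=U, and let U_j be the union of the sets Dep(x), for x∈U_{j−1}, in round −j. That round is independent of U_{j−1}, so

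$$\mathbb E|U_j|\le(1-a/2)^j\,|U|.\tag{4}$$

Almost surely some U_j is empty. From then on, the result on U of running rounds −j,…,−1 does not depend on the initial configuration or on j. These values define a field X on ℤ^d.

If the initial configuration at time −j is drawn independently from μ, the result has law μ. It agrees with X on U with probability tending to 1 as j→∞. So X has law μ.

The algorithm generates U₁,U₂,… until one is empty, drawing and storing random variables only as needed. It then evaluates the spins forwards. Each element of each U_j costs O(1) operations, so by (4) the expected cost is O(|U|). This proves (a).

The field X is a translation-equivariant function of the randomness attached to the sites, which is i.i.d. The coding radius is at most a constant times the first j with U_j=∅ when U={0}. By (4), it has exponential tails. This proves (b). ∎

## 8. The hypotheses

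### 8.1 Finite-range interactions

Consider a system with weight ∏_z F(σ|_{z+[−R,R]^d}), where F is strictly positive. We show that it is a marginal of a strictly positive nearest-neighbour system.

For each z and each y∈z+[−R,R]^d, fix a nearest-neighbour path from y to z inside that box, in a translation-invariant way. Put a hidden spin at each vertex of the path after y. Give consecutive spins along the path, starting with σ_y, the interaction P, where P is a positive stochastic matrix close to the identity.

At z, put a weight F̃ on the spins at the ends of these paths. Here F̃ is obtained from F by applying P^{−j} in each coordinate, with j the length of the corresponding path. It is positive when P is close enough to the identity. Summing out the hidden spins recovers F.

The enlarged system inherits exponential WSM. To see this, fix a boundary condition for V. Condition further on the original spins within distance 2R of V^c, and on the hidden spins of every z whose box is not contained in V. The remaining original spins then have a Gibbs distribution of the original system. If dist(U,V^c)>4R, the enlarged spins on U are obtained from the original spins on N_{2R}(U) by a fixed Markov kernel.

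So, under exponential WSM, Theorem 1 holds for the original system, and so does the representation of Theorem 2 with arbitrarily small η. Statements 4 and 5 of Theorem 3 and analyticity follow from that representation as in Section 6.

### 8.2 Permissiveness cannot be dropped

**Proposition 10.** *There is a nearest-neighbour system on ℤ² that has WSM with f(r)=0 for r≥2, but whose Gibbs measure has no finitary coding with ℙ(radius>r)=o(r^{−2}).*

*Proof.* Consider spanning subgraphs of the square lattice in which every degree is odd. The spin at a site records which of its four edges are present, and neighbouring spins must agree about their common edge. All admissible configurations have equal weight.

Let μ be the law of a fixed perfect matching plus, modulo 2, the boundary of a random set of faces, each included independently with probability 1/2. Every even subgraph is the boundary of a set of faces. So μ is invariant under adding even subgraphs. It is therefore a Gibbs measure, and it gives positive probability to every finite part of an admissible configuration. Spins on sets at distance at least 2 depend on disjoint sets of faces and are independent. This gives the stated WSM.

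Suppose a coding as in the statement exists. Apply its local rules to i.i.d. labels on an n×n torus, with n large and odd. With positive probability, every spin is determined within radius n/10. On this event all constraints hold almost surely, since each constraint involves only a patch of labels distributed as in the plane. We obtain a graph with an odd number of vertices and all degrees odd, which is impossible. ∎
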